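\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Bb}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Ds}{\mathsf D}
\newcommand{\Xs}{\mathsf X}
\newcommand{\Id}{\operatorname{Id}}
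\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Semi-dilute rheology of slender rods]{Semi-dilute rheology of slender rods: derivation of the Doi model with a particle stress of order one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the non-Brownian Doi model, with a particle stress as large as the solvent stress, from the motion of rigid no-slip rods in a three-dimensional Stokes flow. The rods may be passive, heavy, or self-propelled, and their interactions are neither truncated nor regularized. We work in Batchelor's semi-dilute regime, where the number of rods per cubed rod length is of the order of the logarithm of the aspect ratio. For initial configurations that are disentangled and mildly hyperuniform, we prove that the rods never touch and that they follow the characteristics of the Doi model, with a rate, as long as its smooth solution exists. There is no smallness condition on the concentration, the forcing, or the activity. Such configurations approximate every smooth, compactly supported distribution of positions and orientations. Earlier derivations from rigid-body dynamics captured the non-Newtonian stress only as a correction that vanishes in the limit.
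\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{General overview}
Elongated particles turn a Newtonian solvent into a non-Newtonian fluid: the flow orients them, and the stress that they carry depends on their orientation. This feedback is described by the Doi model, which couples the Stokes equation to a kinetic equation for positions and orientations~\cite{Jeffery,Batchelor71,HL,DE}. Its non-Brownian version is the basic model for fiber suspensions~\cite{DA}, and self-propulsion adds the active stress of Saintillan and Shelley~\cite{SS}. In these applications the particle stress is comparable to the solvent stress. Our purpose is to obtain the model in this form, as a limit of the equations of motion of rigid bodies. Three lines of work are relevant.
\begin{enumerate}[---]
\item {\it Dilute dynamics.}\\
For spheres of vanishing volume fraction $\lambda$, the many-particle limit is a transport--Stokes system with the viscosity of the solvent~\cite{JO,Hofer,Mecherbet}. H\"ofer and Schubert~\cite{HS} captured Einstein's $O(\lambda)$ correction. Duerinckx~\cite{D}, whose work is our starting point, treated $N$ non-spherical active particles and derived a Doi-type model under the condition $\lambda\log N\ll1$. There the viscous stress, the active stress, and the buoyancy of the particles are all $O(\lambda)$, so the limit $N\uparrow\infty$ itself is Newtonian. The elastic stress of Brownian particles was derived in~\cite{HLM} for a model that neglects the action of the flow on the particles.
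\smallskip\item {\it The obstruction for particles of fixed shape.}\\
H\"ofer, Mecherbet, and Schubert~\cite{HMS} showed that the $O(\lambda)$ correction to angular velocities depends on the microscopic arrangement of the particles; see also the discussion in~\cite{D}. For a fixed shape, one therefore cannot expect a closed kinetic model once the particle stress is of order one.
\smallskip\item {\it Slender bodies.}\\
Slender-body theory~\cite{Batchelor70} has been justified for one filament by Mori, Ohm, and Spirn~\cite{MOS}, and for the dynamics of a fixed number of rigid filaments by H\"ofer, Prange, and Sueur~\cite{HPS}; in the latter limit the filaments decouple. Hadr\'e and H\"ofer~\cite{HH} recently homogenized the Stokes equation around many slender bodies held at fixed positions, which produces a macroscopic drag.
\end{enumerate}

The regime in which the Doi model should be exact goes back to Batchelor~\cite{Batchelor71}; see also~\cite{SF}. A rod of half-length $\ell$ and radius $a$ carries a stresslet of order $\ell^3/\Lambda$, where $\Lambda=\log(\ell/a)$. A stress of order one thus requires about $\Lambda$ rods per volume $\ell^3$. As $\Lambda\uparrow\infty$, each rod has many neighbors and is weakly affected by each of them, which removes the obstruction above. Two difficulties take its place. First, the rods no longer perturb a known flow, so expansions in the concentration are not available. Second, the rods interlace, and rigid rods cannot cross. Their mutual distance is at best $O(\ell\Lambda^{-1/2})$, much less than their length, while each of them slips through the fluid by a distance of order $\ell$.

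Our way around the second difficulty is geometric. In an affine flow a slender rod slides along a material line, and disjoint material lines stay disjoint. Only the non-affine part of the flow along a rod can thus cause a contact. That part has two sources: the curvature of the macroscopic flow, of size $\ell^2$, and the fluctuating disturbance created by the neighbors, which would have size $\ell\Lambda^{-1/2}$ if they were independent. We show that when both are initially smaller than $\ell\Lambda^{-1/2}$, by an arbitrarily small power of $\Lambda$, the exact dynamics keeps the rods apart and converges to the Doi model. This requires computing the relative velocity of each rod in its neighborhood with an error $o(\ell\Lambda^{-1/2})$, in a system that is not perturbative.

\subsection{Hydrodynamic model for a suspension of rods}
We consider $N$ inertialess rods in a steady Stokes fluid of unit viscosity that fills $\R^3$. Fix a radial function $\theta\in C_c^\infty(B_1)$ with $\theta\ge0$ and $\int\theta=1$, and set $\theta_\ell:=\ell^{-3}\theta(\cdot/\ell)$.

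\subsubsection*{$\bullet$ Slender rigid particles}
The $n$th rod has center $X_n\in\R^3$ and direction $R_n\in\Sp^2$. Its axis $\Gamma_n$ and the rod $I_n$ itself are
\[\gamma_n(s):=X_n+\ell sR_n,\qquad\Gamma_n:=\gamma_n([-1,1]),\qquad I_n:=\{x:\dist(x,\Gamma_n)\le a\},\]
where $a=\ell\exp(-\Lambda)$. We give each rod the weight $\omega:=\ell^3/\Lambda$, and consider
\[\nu_N:=\omega\sum_{n=1}^N\delta_{(X_n,R_n)}.\]
The total mass $N\omega$ will be of order one, and may be large.

\subsubsection*{$\bullet$ Forcing, buoyancy, and activity}
Let $h\in C_c^\infty(\R^3)^3$, $e\in\R^3$, and $\alpha,\beta\in\R$. The mixture is driven by the body force $h$, and each rod has buoyancy $\omega e$. As in~\cite{D}, self-propulsion is modeled by a pair of opposite forces: one acts on the rod along its axis, and the other is spread around the point $X_n+\alpha\ell R_n$. The force on the $n$th rod and the total body force are then
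\[\Fc_n:=\omega e+\tfrac\omega\ell\beta R_n,\qquad h_N:=h-\tfrac\omega\ell\beta\sum_{n=1}^NR_n\,\theta_\ell(\cdot-X_n-\alpha\ell R_n).\]
Passive, neutrally buoyant rods correspond to $\beta=0$ and $e=0$.

\subsubsection*{$\bullet$ Dynamics}
Let $V$ be the space of divergence-free fields in $\dot H^1(\R^3)^3\subset L^6(\R^3)^3$, with scalar product $(v,v'):=\int\nabla v:\nabla v'$. The Stokes equation, the no-slip condition, and the balance of forces and torques on the rods have the following weak form: $u_N\in V$ is a rigid motion on each $I_n$, and
\begin{equation}\label{eq:micro}
(u_N,v)=\int_{\R^3}h_N\cdot v+\sum_{n=1}^N\Fc_n\cdot v(X_n)\quad\text{for all $v\in V$ rigid on each $I_n$.}
\end{equation}
The rods move with this velocity,
\begin{equation}\label{eq:dyn}
\partial_tX_n=u_N(X_n),\qquad\partial_tR_n=\nabla u_N(X_n)R_n,\qquad(X_n,R_n)|_{t=0}=(X_n^\circ,R_n^\circ).
\end{equation}
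By the usual change of variables, $u_N$ depends continuously on the configuration and the right-hand sides of~\eqref{eq:dyn} are locally Lipschitz, as long as the rods are disjoint (compare~\cite[Section~2]{HPS}). There is thus a unique solution, which can be continued while the rods stay bounded and separated.

\subsection{Semi-dilute mean-field description}
The expected limit is the Doi model
\begin{equation}\label{eq:Doi}
\left\{\begin{array}{l}
-\triangle u+\nabla P=h+\rho e+\Div(\Bb\nabla u+\Sigma),\qquad\Div u=0,\\[1mm]
\partial_t\nu+\Div_x(\nu u)+\Div_r\big(\nu\,(\Id-r\otimes r)\nabla u\,r\big)=0,\qquad\nu|_{t=0}=\nu^\circ,
\end{array}\right.
\end{equation}
where the density, Batchelor's viscous stress, and the active stress are
\[\rho:=\int_{\Sp^2}\nu(\cdot,dr),\qquad\Bb E:=\frac{4\pi}3\int_{\Sp^2}(r\cdot Er)\,r\otimes r\,\nu(\cdot,dr),\qquad\Sigma:=\alpha\beta\int_{\Sp^2}r\otimes r\,\nu(\cdot,dr).\]
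No small parameter is left in this system. If $\Phi_t$ denotes the flow of $u$, the kinetic equation says that $\nu^t$ is the image of $\nu^\circ$ under
\begin{equation}\label{eq:char}
(y,r)\mapsto\Big(\Phi_t(y),\frac{\nabla\Phi_t(y)r}{|\nabla\Phi_t(y)r|}\Big).
\end{equation}
We allow $\nu^\circ(y,\cdot)$ to be a measure on $\Sp^2$, and set
\[\|\nu^\circ\|_*:=\sup_{\|\varphi\|_{W^{1,\infty}(\Sp^2)}\le1}\Big\|\int\varphi(r)\,\nu^\circ(\cdot,dr)\Big\|_{H^3(\R^3)},\qquad\Xs:=\{v\in L^6:\nabla v\in H^3\}\subset C_b^2.\]

\subsection{Main results}
We first record that the macroscopic model is well posed.

\begin{prop}[Macroscopic model]\label{prop:wp}
Let $\nu^\circ\ge0$ be compactly supported with $\|\nu^\circ\|_*<\infty$. Then~\eqref{eq:Doi} has a unique maximal solution with $\Phi-\operatorname{id}\in C^1([0,T_*);\Xs)$, where $T_*=T_*(\nu^\circ)\in(0,\infty]$. Among data supported in a fixed ball, $T_*$ is lower semicontinuous and $\Phi$ is continuous with respect to $\|\cdot\|_*$. Moreover $T_*(c\nu^\circ)\to\infty$ as $c\downarrow0$.
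\end{prop}

We fix $0<\kappa\le\frac1{100}$ and let $\Lambda\uparrow\infty$ in the regime
\begin{equation}\label{eq:regime}
\Lambda^{-1/\kappa}\le\ell\le\eta,\qquad\text{where}\quad\eta:=\Lambda^{-\frac12-\kappa}.
\end{equation}
The quantitative result concerns rods that initially point in an arbitrary finite number of directions $r_1,\ldots,r_J$; general distributions are reached in Theorem~\ref{th:data}. So let
\begin{equation}\label{eq:species}
\nu^\circ(y,dr)=\sum_{j=1}^J\rho_j(y)\,\delta_{r_j}(dr),\qquad0\le\rho_j\in C_c^\infty(\R^3),
\end{equation}
and split $\{1,\ldots,N\}$ into families $\Nc_1,\ldots,\Nc_J$ with $R_n^\circ=r_j$ for $n\in\Nc_j$. Given $K,C_0\ge1$, we make two assumptions on the initial configuration.
\begin{enumerate}[(H1)]
\item {\it Disentanglement.} We have $|X_n^\circ|\le C_0$ for all $n$, and the prolonged axes $X_n^\circ+[-K\ell,K\ell]R_n^\circ$ are at mutual distance at least $C_0^{-1}\ell\Lambda^{-1/2}$.
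\smallskip\item {\it Hyperuniformity.} With $y_n:=(X_n^\circ-y)/\ell$, the local Fourier coefficients
\[\Delta_j(y,k):=\frac1\Lambda\sum_{n\in\Nc_j}\theta(y_n)\exp(ik\cdot y_n)-\rho_j(y)\int\theta(y')\exp(ik\cdot y')\,dy'\]
satisfy $|\Delta_j(y,k)|\le C_0\eta$ for all $j$, all $y\in\R^3$, and all $|k|\le\Lambda^{\frac14+\kappa}$.
\end{enumerate}
Assumption~(H1) is the analogue for rods of the separation condition of order $N^{-1/3}$ in~\cite{Hofer,D}. Assumption~(H2) asks for fluctuations slightly below the Poisson level $\Lambda^{-1/2}$, at wavelengths well above the typical distance $\ell\Lambda^{-1/3}$ between centers. Hyperuniformity plays a related role in sedimentation~\cite{DG-sed}. We write $\hat r_j(t,y):=\nabla\Phi_t(y)r_j/|\nabla\Phi_t(y)r_j|$, and $d_{\rm BL}$ for the bounded-Lipschitz distance.

\begin{theor}[Derivation of the Doi model]\label{th:main}
Let $\nu^\circ$ be as in~\eqref{eq:species}, let $T<T_*(\nu^\circ)$, and set $K:=(1+|\beta|T)\sup_{t\le T}\|(\nabla\Phi_t)^{-1}\|_{L^\infty}$. Assume~\eqref{eq:regime}, {\rm(H1)}, and~{\rm(H2)} for some $C_0$. If $\Lambda$ is large enough, the solution of~\eqref{eq:micro}--\eqref{eq:dyn} exists on $[0,T]$, and for all $t\in[0,T]$,
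\begin{align*}
\min_{n\ne m}\dist(I_n^t,I_m^t)&\,\gtrsim\,\ell\Lambda^{-\frac12},\\
\max_j\max_{n\in\Nc_j}\Big(|X_n^t-\Phi_t(X_n^\circ)|+|R_n^t-\hat r_j(t,X_n^\circ)|\Big)&\,\lesssim\,\Lambda^{-\frac12-\frac\kappa2},\\
\|u_N^t-u^t\|_{(L^2+L^6)(\R^3)}+d_{\rm BL}(\nu_N^t,\nu^t)&\,\lesssim\,\Lambda^{-\frac12-\frac\kappa2}.
\end{align*}
The constants and the threshold for $\Lambda$ depend only on $\nu^\circ,h,e,\alpha,\beta,\theta,\kappa,T,C_0$.
\end{theor}

The second theorem shows that the assumptions put no restriction on the limiting distribution. A direction is called rational if it is parallel to a vector of $\Z^3$.

\begin{theor}[Arbitrary initial distributions]\label{th:data}
Assume~\eqref{eq:regime}.
\begin{enumerate}[(i)]
\item Let $\nu^\circ$ be as in~\eqref{eq:species}, with rational and pairwise non-parallel directions, and let $K\ge1$. There is $C_0$ such that, for large $\Lambda$, the random configuration of Section~\ref{sec:data} satisfies {\rm(H1)} and {\rm(H2)} with probability at least $1-\exp(-\Lambda^{1/50})$.
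\smallskip\item Let $0\le\nu^\circ\in C_c^\infty(\R^3\times\Sp^2)$ and $T<T_*(\nu^\circ)$. Along any sequence of parameters $(\ell,\Lambda)$ with $\Lambda\uparrow\infty$, there are initial configurations for which no collision occurs on $[0,T]$ and, uniformly on $[0,T]$,
\[d_{\rm BL}(\nu_N^t,\nu^t)\to0,\qquad u_N^t\to u^t\quad\text{in $L^2_{\rm loc}(\R^3)$}.\]
\end{enumerate}
\end{theor}

To our knowledge, this is the first derivation of the Doi model from rigid no-slip bodies in which the non-Newtonian stress survives in the limit. It covers the three effects considered in~\cite{D}, each now of order one: the viscous stress, the active stress, and the buoyancy of non-spherical particles. For the last one, such a scaling was explicitly left open there.

\begin{rem}[Scope]
The data are well prepared. Independently placed rods do not satisfy~(H1)--(H2); the heuristics above suggest that they come into near contact, and we prove nothing about them. Brownian motion is not included, and the swimming speed $\beta\ell/4\pi$ vanishes in the limit. By~\eqref{eq:regime} the aspect ratio is exponentially large in a power of $1/\ell$, so the volume fraction tends to zero. The problem at fixed volume fraction is not addressed.
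\end{rem}

Section~\ref{sec:prelim} computes the response of one rod up to a relative error $(\log\Lambda)^2/\Lambda$. Section~\ref{sec:line} uses this to replace the rods by mollified line forces, and Section~\ref{sec:stress} compares these forces with the Doi stress. Section~\ref{sec:CZ} inverts the resulting operator in $L^p$, with no smallness condition. Section~\ref{sec:concl} concludes by a continuity argument on separation and mean-field error together, in the spirit of~\cite{HJ,Hofer,D}. The macroscopic position error may be much larger than $\ell$, so rods are compared with the flow of the coarse-grained \emph{microscopic} velocity, and not directly with $\Phi$.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item We write $\lesssim$ for $\le$ up to a constant with the dependence allowed in Theorem~\ref{th:main}, and $\Lambda$ is always large. We set $(\nabla v)_{ik}=\partial_kv_i$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
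\[\e:=(\log\Lambda)^2/\Lambda,\qquad\tau:=\eta^{1/2},\qquad p:=12/\kappa^2.\]
Note that $\e\ll\eta$, and that $\ell^{-3/p}\le\Lambda^{\kappa/4}$ by~\eqref{eq:regime}.
\item The Stokeslet is $\Gc(x)=\frac1{8\pi|x|}(\Id+\frac{x\otimes x}{|x|^2})$. Fix a radial $\chi\in C_c^\infty(B_1)$ with $\int\chi=1$ and $\int|x|^2\chi=0$. Let $S_r$ be the convolution with $\chi_r:=r^{-3}\chi(\cdot/r)$, and set $S:=S_{\tau\ell}$. As $\Gc$ is biharmonic away from $0$,
\begin{equation}\label{eq:SG}
S_r\Gc=\Gc\quad\text{outside $B_r$},\qquad|\nabla^iS_r\Gc(x)|\lesssim_i(r+|x|)^{-1-i}.
\end{equation}
\item We set $M_rF(x):=(\fint_{B_r(x)}|F|^2)^{1/2}$ and $M:=M_{L_0\ell}$, where the constant $L_0\ge10$ is fixed in Section~\ref{sec:stress}. Denoting by $\|\cdot\|_q$ the norm of $L^q(\R^3)$, we have $\|M_rF\|_2=\|F\|_2$ and
\[\|M_rF\|_p\le\|F\|_p,\qquad\|M_{5r}F\|_p\lesssim\|M_rF\|_p,\qquad\|M_rF\|_\infty\lesssim r^{-3/p}\|M_rF\|_p.\]
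\end{enumerate}

\section{Preliminary on slender bodies}\label{sec:prelim}

\subsection{A single rod}
Consider one rod $I$, with center $X$, direction $R$, and axis $\gamma$. Let $Z\supset I$ be the closed coaxial cylinder of radius $2a$ and half-length $\ell+2a$. We call a field $W$ \emph{admissible} if it is Lipschitz and divergence-free on $Z$, and we set
\[\|W\|:=\sup_Z|W|+\Lambda^{-10}\ell\sup_Z|\nabla W|,\qquad[W]:=\inf_{c\in\R^3}\|W-c\|,\qquad\langle W\rangle:=\tfrac12\int_{-1}^1W\circ\gamma.\]
Let $\Pi$ be the orthogonal projection in $L^2(-1,1)^3$ onto the rigid velocities of the axis, $\{s\mapsto c+sc':c'\cdot R=0\}$. It commutes with the drag matrix $\Ds:=2\Id-R\otimes R$. We define
\begin{align*}
b^0(W,W')&:=\frac{2\pi\ell}\Lambda\int_{-1}^1(W\circ\gamma)\cdot\Ds(W'\circ\gamma),\\
b(W,W')&:=\frac{2\pi\ell}\Lambda\int_{-1}^1(1-\Pi)(W\circ\gamma)\cdot\Ds(1-\Pi)(W'\circ\gamma).
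\end{align*}
For the $n$th rod, all these objects carry an index $n$. In the proofs of this subsection we rescale to $\ell=1$, $X=0$, $R=e_3$.

\begin{lem}[Extension]\label{lem:ext}
Let $\zeta$ be admissible with $|\zeta|+a|\nabla\zeta|\le m$ on $Z$, where $m$ depends only on the axial coordinate $x_3$. Then $\zeta|_I$ has an extension $z\in V$ with $\|\nabla z\|_2^2\lesssim\int m^2dx_3$.
\end{lem}

\begin{proof}
Define
\[\psi(x):=\int_0^1\big(-tx_2\zeta_3,\;tx_1\zeta_3,\;x_2\zeta_1-x_1\zeta_2\big)\,dt,\]
with $\zeta$ evaluated at $(tx_1,tx_2,x_3)$. Using $\Div\zeta=0$ we find $\curl\psi=\zeta$, and $|\psi|+a|\nabla\psi|\lesssim am$. Take a cutoff $\phi$ supported in $Z$, equal to $1$ on $I$, with $|\nabla^i\phi|\lesssim a^{-i}$ for $i\le2$. Then $z:=\curl(\phi\psi)=\phi\zeta+\nabla\phi\times\psi$ satisfies $|\nabla z|\lesssim m/a$.
\end{proof}

Rotations of the rod about its own axis meet almost no resistance, so we factor them out. Let $V_0$ be the space of $v\in V$ that are a multiple of $R\times(x-X)$ on $I$. For admissible $W$, let $\widetilde W$ be the orthogonal projection onto $V_0^\perp$ of any extension in $V$ of $W|_I$. The next lemma is a form of resistive force theory. The approximation by line potentials is classical~\cite{Batchelor70}, and a rigorous version is in~\cite{HPS}. We need a relative error well below $\Lambda^{-1/2}$, which comes from the bilinear structure.

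\begin{lem}[Resistance]\label{lem:res}
For admissible $W,W'$,
\[\big|(\widetilde W,\widetilde W')-b^0(W,W')\big|\lesssim\frac{\e\ell}\Lambda\|W\|\|W'\|.\]
\end{lem}

\begin{proof}
Assume $\|W\|=\|W'\|=1$, and set
\[g(s):=\frac{2\pi}\Lambda\Ds W(se_3),\qquad\Pc(x):=\int_{-1}^1S_a\Gc(x-se_3)g(s)\,ds.\]
For $v\in V$ we have $(\Pc,v)=\int_{-1}^1g(s)\cdot S_av(se_3)\,ds$. This depends only on $v|_I$ and vanishes on $V_0$, so $\Pc\in V_0^\perp$.

By~\eqref{eq:SG}, $|\Pc|\lesssim1$ and $a|\nabla\Pc|\lesssim1/\Lambda$ on $Z$. Let $x\in Z$ with $|x_3|\le1-\Lambda^{-10}$. The ranges $|s-x_3|\ge\Lambda^{-10}$ and $|s-x_3|\le4a$ contribute $O(\Lambda^{-1}\log\Lambda)$ to $\Pc(x)$. In the remaining range, replacing $g(s)$ by $g(x_3)$ and $S_a\Gc(x-se_3)$ by $\Gc((x_3-s)e_3)$ costs $O(1/\Lambda)$. As $(\Id+e_3\otimes e_3)\Ds=2\Id$, we get
\[\Pc(x)=\frac\Lambda{4\pi}(\Id+e_3\otimes e_3)g(x_3)+O\Big(\frac{\log\Lambda}\Lambda\Big)=W(x)+O\Big(\frac{\log\Lambda}\Lambda\Big).\]
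Hence $\zeta:=\Pc-W$ satisfies the assumption of Lemma~\ref{lem:ext} with
\[m=C\big(\Lambda^{-1}\log\Lambda+\mathbf 1_{|x_3|\ge1-\Lambda^{-10}}\big),\]
and $\|\nabla\widetilde\zeta\|_2^2\lesssim\e/\Lambda$. Define $g',\Pc',\zeta'$ in the same way from $W'$. Since $\widetilde W=\Pc-\widetilde\zeta$,
\[(\widetilde W,\widetilde W')=(\Pc,\widetilde W')-(\Pc',\widetilde\zeta)+(\widetilde\zeta,\widetilde\zeta').\]
The first term is $\int g\cdot S_aW'=b^0(W,W')+O(a\Lambda^{10})$. The second is $\int g'\cdot S_a\zeta=O(\Lambda^{-2}\log\Lambda)$. The third is $O(\e/\Lambda)$.
\end{proof}

\begin{prop}[A free rod in an ambient flow]\label{prop:one}
Let $W$ be admissible and $\Fc\in\R^3$. Let $w\in V$ be such that $w+W$ is rigid on $I$, and $(w,v)=\Fc\cdot v(X)$ for all $v\in V$ rigid on $I$. Set $f(W'):=(w,\widetilde W')$ and $\mu:=[W]+\Lambda|\Fc|/\ell$. Then, for admissible $W'$,
\begin{align}
\big|f(W')+b(W,W')-\Fc\cdot\langle W'\rangle\big|&\lesssim\frac{\e\ell}\Lambda\,\mu\,[W'],\label{eq:one-force}\\
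\sup_{[-1,1]}\Big|(w+W)\circ\gamma-\Pi(W\circ\gamma)-\frac\Lambda{4\pi\ell}\Ds^{-1}\Fc\Big|&\lesssim\e\mu.\label{eq:one-vel}
\end{align}
In particular,
\begin{equation}\label{eq:one-bound}
|f(W')|\lesssim\frac{\ell\mu}\Lambda\Big(\int_{-1}^1|W'\circ\gamma|+\e\|W'\|\Big).
\end{equation}
\end{prop}

\begin{proof}
The left-hand sides of~\eqref{eq:one-force} and~\eqref{eq:one-vel} do not change if constants are added to $W,W'$, so it suffices to prove these bounds with $\|\cdot\|$ in place of $[\cdot]$. Let $\mathcal R$ be the space of rigid motions with angular velocity orthogonal to $R$. On $\mathcal R$, Lemma~\ref{lem:res} gives $(\widetilde Q,\widetilde Q)\gtrsim\|Q\|^2/\Lambda$.

The assumptions imply $w\in V_0^\perp$, so $w=\widetilde Q-\widetilde W$ for the element $Q\in\mathcal R$ that coincides with $w+W$ on the axis. Define $Q_0\in\mathcal R$ by $Q_0\circ\gamma=\Pi(W\circ\gamma)+\frac\Lambda{4\pi}\Ds^{-1}\Fc$. Then $\|Q_0-W\|\lesssim\mu$ and
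\begin{equation}\label{eq:Q0}
b^0(Q_0-W,W')=-b(W,W')+\Fc\cdot\langle W'\rangle.
\end{equation}
For $Q_1:=Q-Q_0$, this gives $b^0(Q_0-W,Q_1)=\Fc\cdot Q_1(X)=(w,\widetilde Q_1)$. By Lemma~\ref{lem:res},
\[(\widetilde Q_1,\widetilde Q_1)=b^0(Q_0-W,Q_1)-(\widetilde Q_0-\widetilde W,\widetilde Q_1)\lesssim\tfrac\e\Lambda\mu\|Q_1\|.\]
Thus $\|Q_1\|\lesssim\e\mu$, which is~\eqref{eq:one-vel}. Applying Lemma~\ref{lem:res} to $f(W')=(\widetilde Q_1+\widetilde Q_0-\widetilde W,\widetilde W')$ and using~\eqref{eq:Q0}, we get~\eqref{eq:one-force}. Finally,~\eqref{eq:one-bound} follows because $1-\Pi$ is self-adjoint and $|(1-\Pi)(W\circ\gamma)|\lesssim[W]$.
\end{proof}

\subsection{Separated families of rods}
We say that a configuration is \emph{separated} if
\begin{equation}\label{eq:sep}
\max_n|X_n|\lesssim1,\qquad\delta:=\min_{n\ne m}\dist(\Gamma_n,\Gamma_m)\gtrsim\ell\Lambda^{-1/2}.
\end{equation}

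\begin{lem}[Counting and traces]\label{lem:trace}
Assume~\eqref{eq:sep}.
\begin{enumerate}[(i)]
\item For $\ell\Lambda^{-1/2}\lesssim r\lesssim\ell$, a ball of radius $r$ meets $O(\Lambda r^2/\ell^2)$ axes. In particular $N\omega\lesssim1$.
\item For all $\varphi\ge0$, we have $\omega\sum_n\int_{-1}^1\big(\fint_{B_{2\tau\ell}(\gamma_n(s))}\varphi\big)ds\lesssim\int\varphi$.
\item Let $z\in H^1_{\rm loc}(\R^3)^3$, $x\in\R^3$, and $x'\in B_{L_0\ell/2}(x)$. For the indices $n$ such that $\Gamma_n\subset B_{L_0\ell/2}(x)$, set $t_n(z):=\ell^{-1}\|Sz\circ\gamma_n-S_\ell z(x')\|_{L^2(-1,1)}$. Then
\[\frac1\Lambda\sum_nt_n(z)^2\lesssim M\nabla z(x)^2,\qquad\max_nt_n(z)\lesssim(\log\Lambda)\,M\nabla z(x).\]
\end{enumerate}
\end{lem}

\begin{proof}
If $r\le\ell$, an axis that meets $B_r(x)$ contains a segment of length $r$ in $B_{2r}(x)$. The neighborhoods of these segments of radius $c\ell\Lambda^{-1/2}$ are disjoint, and comparing volumes gives~(i). It follows that $\sum_n|\{s:|\gamma_n(s)-x|\le2\tau\ell\}|\lesssim\Lambda\tau^3$, which gives~(ii) by Fubini's theorem.

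The first bound in~(iii) follows from Jensen's inequality, from~(ii) with $\varphi=|z-S_\ell z(x')|^2\mathbf 1_{B_{L_0\ell}(x)}$, and from Poincar\'e's inequality. For the second, let $\tau\ell\le r\le r'\le\min(2r,\ell)$. We have $|S_rz-S_{r'}z|\lesssim rM_{2r}\nabla z$ pointwise, and integrating the square along the axis gives
\[\|(S_rz-S_{r'}z)\circ\gamma_n\|_{L^2(-1,1)}\lesssim\ell M\nabla z(x).\]
We sum over the $O(\log\Lambda)$ dyadic scales between $\tau\ell$ and $\ell$, and use $|\nabla S_\ell z|\lesssim M\nabla z(x)$ on $B_{L_0\ell/2}(x)$.
\end{proof}

\section{Reduction to line forces}\label{sec:line}
We first split $u_N$ into the disturbances of the individual rods. Since the rods are disjoint, a cutoff and Bogovskii's operator~\cite[Section~III.3]{Galdi} provide bounded linear maps $E_n:V\to V$ such that $E_nv=v$ on $I_n$ and $E_nv=0$ on the other rods. Define $w_n\in V$ by $(w_n,v)=(u_N-\Gc*h_N,E_nv)$. As $v-\sum_nE_nv$ vanishes on all rods,~\eqref{eq:micro} gives
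\[u_N=\Gc*h_N+\sum_nw_n,\qquad(w_n,v)=\Fc_n\cdot v(X_n)\quad\text{if $v$ is rigid on $I_n$}.\]
Let $f_n$ be the functional associated with $w_n$ as in Proposition~\ref{prop:one}. Then $w_n(x)=f_n(\Gc(x-\cdot))$ outside $Z_n$, where $f_n$ acts column by column. For a separated configuration, the ambient field $U_n:=u_N-w_n$ is smooth near $Z_n$, so Proposition~\ref{prop:one} applies with $W=U_n$ and $\Fc=\Fc_n$. It does so with $\mu\lesssim\ell A$, where
\[A:=1+\ell^{-1}\max_n[U_n]_n<\infty.\]
We show in Section~\ref{sec:CZ} that $A\lesssim1$. The point of the next result is that all the ambient fields are close to one and the same mollified field.

\begin{prop}[Line model]\label{prop:line}
Assume~\eqref{eq:sep}. For all $n$ and all $v\in V$,
\begin{gather}
\|U_n-S^2u_N\|_n\lesssim\ell\eta A,\label{eq:ambient}\\
\sup_{[-1,1]}\Big|u_N\circ\gamma_n-\Pi_n(S^2u_N\circ\gamma_n)-\frac{\beta\ell}{4\pi}R_n\Big|\lesssim\ell\eta A,\label{eq:vel}\\
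\Big|(Su_N,v)+\sum_nb_n(S^2u_N,Sv)-\mathcal L_N(v)\Big|\lesssim\eta A\int\langle x\rangle^{-2}M\nabla v,\label{eq:line}
\end{gather}
where $\mathcal L_N(v):=\int h_N\cdot Sv+\sum_n\Fc_n\cdot\langle Sv\rangle_n$.
\end{prop}

\begin{proof}
We split the proof into two steps.

\step1 Proof of~\eqref{eq:ambient} and~\eqref{eq:vel}.\\
By~\eqref{eq:SG}, the kernel $H:=\Gc-S^2\Gc$ is supported in $B_{2\tau\ell}$ and satisfies $|\nabla^iH|\lesssim_i|x|^{-1-i}$. For $x\in Z_n$,
\[(U_n-S^2u_N)(x)=H*h_N(x)-f_n(S^2\Gc(x-\cdot))+\sum_{m\ne n}f_m(H(x-\cdot)).\]
Lemma~\ref{lem:trace}(i) gives $\|h_N\|_\infty\lesssim1/\ell$, so the first term is $O(\ell\tau^2)$. By~\eqref{eq:one-bound}, the second is
\[O\Big(\frac{\ell A}\Lambda\Big(\log\Lambda+\frac\e\tau\Big)\Big)=O(\ell\eta A).\]
In the sum, only the rods with $d_m:=\dist(x,\Gamma_m)\in[\delta/2,3\tau\ell]$ contribute, and
\[|f_m(H(x-\cdot))|\lesssim\frac{\ell A}\Lambda\Big(\log\frac{6\tau\ell}{d_m}+\frac{\e\ell}{d_m}\Big).\]
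There are $O(\Lambda\tau^24^{-i})$ rods with $d_m\simeq2^{-i}\tau\ell$. The sum is therefore $O(\ell A(\tau^2+\e\tau))=O(\ell\eta A)$.

For the gradient in $x$ a crude bound suffices. There are $O(\Lambda)$ nonzero terms, each of size $O(A)$, so $|\nabla(U_n-S^2u_N)|\lesssim\Lambda A$ on $Z_n$. This proves~\eqref{eq:ambient}. Since $\frac\Lambda{4\pi\ell}\Ds_n^{-1}\Fc_n=\frac{\beta\ell}{4\pi}R_n+O(\ell^2)$ and $\ell\le\eta$, the bound~\eqref{eq:vel} follows from~\eqref{eq:one-vel}.

\step2 Proof of~\eqref{eq:line}.\\
We have $(Su_N,v)=(u_N,Sv)=\int h_N\cdot Sv+\sum_nf_n(Sv)$. By~\eqref{eq:one-force} and~\eqref{eq:ambient}, the left-hand side of~\eqref{eq:line} is bounded by $C\eta A\frac\omega\ell\sum_n[Sv]_n$. Now
\[\ell^{-1}[Sv]_n\lesssim\int_{-1}^1|\nabla Sv|\circ\gamma_n+\Lambda^{-10}(\tau\ell)^{-3}\int_{B_{2\ell}(X_n)}|\nabla v|.\]
By Lemma~\ref{lem:trace}(i)--(ii), $\frac\omega\ell\sum_n[Sv]_n$ is thus bounded by $C$ times the integral of $|\nabla v|$ over a fixed ball.
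\end{proof}

\section{Convergence of the particle stress}\label{sec:stress}
From now on we work under the assumptions of Theorem~\ref{th:main}. In this section and the next, the time $t\in[0,T]$ is fixed and dropped from the notation. The swimming of the rods along material lines is recorded by
\[o_j(t,y):=\sigma_j(t,y)\nabla\Phi_t(y)r_j,\qquad\sigma_j(t,y):=\frac\beta{4\pi}\int_0^t\frac{dt'}{|\nabla\Phi_{t'}(y)r_j|}.\]
The functions $\hat r_j,o_j$ are bounded and Lipschitz in $y$, and $\rho,\Bb,\Sigma$ are Lipschitz in $x$.

Let $\Psi$ be a volume-preserving $C^1$ diffeomorphism of $\R^3$, to be chosen in Section~\ref{sec:concl}. For $n\in\Nc_j$, we measure the deviation of the $n$th rod by
\[\xi_n:=\ell^{-1}\big|X_n-\Psi(X_n^\circ)-\ell o_j(X_n^\circ)\big|+\big|R_n-\hat r_j(X_n^\circ)\big|,\]
and we assume that
\begin{equation}\label{eq:close}
\|\Psi-\Phi\|_{W^{1,\infty}}+\max_n\xi_n\le\Lambda^{-\frac12-\frac\kappa4}.
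\end{equation}
Then $\Psi$ is bi-Lipschitz with uniform constants.

\begin{lem}[Separation]\label{lem:sep}
Condition~\eqref{eq:close} implies~\eqref{eq:sep}.
\end{lem}

\begin{proof}
For $n\in\Nc_j$ and $|s|\le1$, set $s':=\sigma_j(X_n^\circ)+s/|\nabla\Phi(X_n^\circ)r_j|$. Then $|s'|\le K$, and a Taylor expansion gives
\[|\gamma_n(s)-\Psi(X_n^\circ+\ell s'r_j)|\lesssim\ell\big(\xi_n+\|\nabla\Psi-\nabla\Phi\|_\infty+\ell\big)\lesssim\ell\Lambda^{-\frac12-\frac\kappa4}.\]
By~(H1), the images under $\Psi$ of the prolonged axes are at mutual distance $\gtrsim\ell\Lambda^{-1/2}$.
\end{proof}

We now fix $L_0$ so large that, whenever $|X_n^\circ-y|\le\ell$, the ball $B_{L_0\ell/4}(\Psi(y))$ contains $\Psi(B_{2\ell}(y))$ and $B_{(3+|\alpha|)\ell}(X_n)$. We also fix a ball $B^\circ$ so large that the supports of the $\rho_j$ and the points $X_n^\circ$ are at distance at least $1$ from its complement, and likewise for $D:=\Psi(B^\circ)$, the rods, and the supports of $\rho$ and $h$. Define an error density $\Ec$, which vanishes outside $D$, by
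\[\Ec(\Psi(y)):=\eta\log\Lambda+\|\Psi-\Phi\|_\infty+\sup_{B_\ell(y)}|\nabla\Psi-\nabla\Phi|+\Big(\frac1\Lambda\sum_{n:|X_n^\circ-y|\le\ell}\xi_n^2\Big)^{\frac12},\qquad y\in B^\circ.\]
Under~\eqref{eq:close} we have $\|\Ec\|_\infty\lesssim\Lambda^{-1/2}$. We write $F^*(x):=\sup_{B_{L_0\ell}(x)}|F|$.

\begin{prop}[Consistency]\label{prop:cons}
Assume~\eqref{eq:close}. For all $W\in C^2(\R^3)^3$ and $v\in V$,
\begin{equation}\label{eq:cons1}
\Big|\sum_nb_n(W,Sv)-\int\Bb\nabla W:\nabla v\Big|\lesssim\int_D\big(\Ec\,(\nabla W)^*+\ell\,(\nabla^2W)^*\big)M\nabla v,
\end{equation}
and
\begin{equation}\label{eq:cons2}
\Big|\mathcal L_N(v)-\int(h+\rho e)\cdot v+\int\Sigma:\nabla v\Big|\lesssim\int\big(\Ec+\|\Ec\|_p\langle x\rangle^{-2}\big)M\nabla v.
\end{equation}
\end{prop}

\begin{proof}
For $r\in\Sp^2$, define two measures of zero total mass on $\R^3$ by
\[\int\varphi\,dm_r^0:=2\pi\int_{-1}^1s\,\varphi(sr)\,ds,\qquad\int\varphi\,dm_r^1:=\frac\beta2\int_{-1}^1\varphi(sr)\,ds-\beta\,\theta*\varphi(\alpha r).\]
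Their first moments are $\frac{4\pi}3r$ and $-\alpha\beta r$, and their Fourier transforms are bounded by $C(1+|k\cdot r|)^{-1}$. Set
\[\Tc^i(X,r):=\ell^{-1}\int r\cdot Sv(X+\ell x)\,m^i_r(dx),\qquad i=0,1.\]
For an affine field $W$ with gradient $E$, we have $(1-\Pi_n)(W\circ\gamma_n)(s)=\ell s(R_n\cdot ER_n)R_n$. Therefore
\begin{gather}
b_n(W,Sv)=\omega(R_n\cdot ER_n)\,\Tc^0(X_n,R_n)\qquad\text{for such $W$},\label{eq:T0}\\
\mathcal L_N(v)=\int h\cdot Sv+\omega\sum_ne\cdot\langle Sv\rangle_n+\omega\sum_n\Tc^1(X_n,R_n).\label{eq:T1}
\end{gather}
In each sum over $n$ we insert the partition of unity $\omega=\frac1\Lambda\int\theta(y_n)\,dy$, where $y_n=(X_n^\circ-y)/\ell$. In the first two steps, $y\in B^\circ$ and $j$ are fixed, and $n\in\Nc_j$ ranges over the $O(\Lambda)$ indices with $|y_n|\le1$. We abbreviate
\[x_0:=\Psi(y),\qquad F:=\nabla\Phi(y),\qquad\hat r:=\hat r_j(y),\qquad o:=o_j(y).\]

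\step1 Replacing the rods by an affine image of the initial configuration.\\
Let $\hat X_n:=x_0+\ell(Fy_n+o)$. By a Taylor expansion,
\[\hat\xi_n:=\ell^{-1}|X_n-\hat X_n|+|R_n-\hat r|\lesssim\xi_n+\ell+\sup_{B_\ell(y)}|\nabla\Psi-\nabla\Phi|.\]
Hence $\frac1\Lambda\sum_n\hat\xi_n^2\lesssim\Ec(x_0)^2$ and $\hat\xi_n\ll\tau$. With $t_n$ as in Lemma~\ref{lem:trace}(iii) for $x=x'=x_0$, set
\[\bar t_n:=t_n(v)+\int_{-1}^1\Big(\fint_{B_{2\tau\ell}(\gamma_n(s))}|\nabla v|\Big)ds+M\nabla v(x_0).\]
Lemma~\ref{lem:trace}(ii)--(iii) gives $\frac1\Lambda\sum_n\bar t_n^2\lesssim M\nabla v(x_0)^2$. For $|x-x'|\le\tau\ell$ we have $|Sv(x)-Sv(x')|\lesssim|x-x'|\fint_{B_{2\tau\ell}(x)}|\nabla v|$. As the measures $m_r^i$ have zero mass, we deduce
\[|\Tc^i(X_n,R_n)|\lesssim\bar t_n,\qquad|\Tc^i(X_n,R_n)-\Tc^i(\hat X_n,\hat r)|\lesssim\hat\xi_n\bar t_n.\]
Expanding $W$ at $x_0$ and using~\eqref{eq:T0}, we also get
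\[\big|\omega^{-1}b_n(W,Sv)-(\hat r\cdot\nabla W(x_0)\hat r)\,\Tc^0(\hat X_n,\hat r)\big|\lesssim\big(\hat\xi_n(\nabla W)^*(x_0)+\ell(\nabla^2W)^*(x_0)\big)\bar t_n.\]
We sum over $n$ with the Cauchy--Schwarz inequality, integrate over $y$, and use that $\Psi$ preserves volume. The resulting errors are bounded by the right-hand sides of~\eqref{eq:cons1} and~\eqref{eq:cons2}.

\step2 Replacing the sum by an integral: proof that
\begin{equation}\label{eq:disc}
\Big|\frac1\Lambda\sum_n\theta(y_n)\Tc^i(\hat X_n,\hat r)-\rho_j(y)\int\theta(y')\Tc^i\big(x_0+\ell(Fy'+o),\hat r\big)dy'\Big|\lesssim\eta(\log\Lambda)M\nabla v(x_0).
\end{equation}
Multiply $x\mapsto\ell^{-1}(v(x_0+\ell x)-S_\ell v(x_0))$ by a cutoff equal to $1$ on $B_{L_0/2}$ and supported in $B_{L_0}$. Write the product as $\int\hat v(k)\exp(ik\cdot x)\,dk$. By Poincar\'e's inequality, $\int|k|^2|\hat v|^2\lesssim M\nabla v(x_0)^2$. The left-hand side of~\eqref{eq:disc} is bounded by
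\[C\int|\hat v(k)|\,\frac{|\hat\chi(\tau k)|\,|\Delta_j(y,F^Tk)|}{1+|k\cdot\hat r|}\,dk\lesssim M\nabla v(x_0)\bigg(\int\frac{|\hat\chi(\tau k)|^2|\Delta_j(y,F^Tk)|^2}{|k|^2(1+|k\cdot\hat r|)^2}\,dk\bigg)^{\frac12}.\]
The average of $(1+|k\cdot\hat r|)^{-2}$ over the sphere $|k|=s$ is $(1+s)^{-1}$. By~(H2), the region $|F^Tk|\le\Lambda^{1/4+\kappa}$ thus contributes $O(\eta^2\log\Lambda)$ to the last integral. Outside this region we have $|\Delta_j|\lesssim1$ and $\tau|k|\gtrsim\Lambda^{\kappa/2}$, so the contribution is smaller than any power of $1/\Lambda$. This proves~\eqref{eq:disc}.

\step3 Identification of the stresses.\\
Since $m_{\hat r}^i$ has zero mass, $\int\varphi\,dm^i_{\hat r}=\iint_0^1\nabla\varphi(sx)\cdot x\,ds\,m^i_{\hat r}(dx)$. Hence
\[\int\theta(y')\Tc^i\big(x_0+\ell(Fy'+o),\hat r\big)dy'=\int\hat r\cdot\nabla v(x_0+\ell x)\,\Kc^i_{j,y}(x)\,dx,\]
where the vector kernel $\Kc^i_{j,y}$ is the convolution of $\chi_\tau$, of $\theta(F^{-1}(\cdot-o))$, and of the measure $\varphi\mapsto\iint_0^1\varphi(sx)\,x\,ds\,m^i_{\hat r}(dx)$. This kernel is bounded, supported in $B_{L_0/2}$, and Lipschitz in $y$, uniformly in $\Lambda$. Its integral is the first moment of $m^i_{\hat r}$.

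Set $c_j^0(y):=\hat r_j(y)\cdot\nabla W(\Psi(y))\hat r_j(y)$ and $c_j^1:=1$. Up to admissible errors, Steps~1 and~2 replace $\sum_nb_n(W,Sv)$ and $\omega\sum_n\Tc^1(X_n,R_n)$ by $\int\Theta^0:\nabla v$ and $\int\Theta^1:\nabla v$, where
\[\Theta^i(x):=\sum_j\int\rho_j(y)c_j^i(y)\,\hat r_j(y)\otimes\Kc^i_{j,y}\Big(\frac{x-\Psi(y)}\ell\Big)\frac{dy}{\ell^3}.\]
Only the points with $|y-\Psi^{-1}(x)|\lesssim\ell$ contribute. We freeze $y$ at $\Psi^{-1}(x)$ everywhere except in the argument of the kernel, and integrate using that $\Psi$ preserves volume. We then replace $\Psi^{-1}(x)$ by $\Phi^{-1}(x)$ in $\rho_j$ and $\hat r_j$. In view of~\eqref{eq:char}, this gives
\begin{gather*}
|\Theta^0-\Bb\nabla W|(x)\lesssim\sup_{B_{L_0\ell/2}(x)}\Big((\ell+\|\Psi-\Phi\|_\infty)|\nabla W|+\ell|\nabla^2W|\Big),\\
|\Theta^1+\Sigma|\lesssim\ell+\|\Psi-\Phi\|_\infty.
\end{gather*}
Both differences are supported well inside $D$. As $\int\varphi|\nabla v|\lesssim\int(\sup_{B_\ell(x)}\varphi)M\nabla v$ for $\varphi\ge0$, this proves~\eqref{eq:cons1} and deals with the last term in~\eqref{eq:T1}.

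\step4 Body forces.\\
We have $\int h\cdot(Sv-v)=O(\ell)\int_D|v|$. In the buoyancy term, Lemma~\ref{lem:trace}(iii) allows us to replace $\langle Sv\rangle_n$ by $S_\ell v(\Psi(y))$ with an error $O(\ell)\int_DM\nabla v$. By~(H2) with $k=0$, what remains is
\[\sum_j\int\rho_j(y)\,e\cdot S_\ell v(\Psi(y))\,dy+O(\eta)\int_{D}|S_\ell v|.\]
The function $\sum_j\rho_j\circ\Psi^{-1}$ is Lipschitz, and differs from $\rho$ by $O(\|\Psi-\Phi\|_\infty)$. So the above equals $\int\rho e\cdot v$, up to $C(\eta+\|\Psi-\Phi\|_\infty)$ times the integral of $|v|$ over a fixed ball. Since $|v|\lesssim|\cdot|^{-2}*|\nabla v|$, that integral is $O(\int\langle x\rangle^{-2}M\nabla v)$. As $\eta+\|\Psi-\Phi\|_\infty\lesssim\|\Ec\|_p$, we obtain~\eqref{eq:cons2}.
\end{proof}

\section{Large-scale estimate on the fluid velocity}\label{sec:CZ}
The line model is governed by the symmetric form
\[\mathfrak a(z,v):=(z,v)+\sum_nb_n(Sz,Sv),\]
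in which the second term is not small. An energy estimate alone would not control individual rods, so we need an $L^p$ estimate with $p$ large. As in homogenization theory~\cite{AL,DG}, we borrow regularity from the limiting operator on scales much larger than $\ell$, and use the energy below those scales.

We rely on the following classical interior estimate, see e.g.~\cite{DK} or~\cite[Section~7]{GS}. If $\Bb$ is bounded, Lipschitz, and nonnegative, and if $z\in H^1(B_2)^3$ is divergence-free with $-\Div((\Id+\Bb)\nabla z)+\nabla P=\Div F$ in $B_2$, then
\[\|\nabla z\|_{L^p(B_1)}\lesssim\|F\|_{L^p(B_2)}+\|\nabla z\|_{L^2(B_2)}.\]
Summing over unit balls and using the Hahn--Banach theorem, we get for $z\in V$,
\begin{equation}\label{eq:classical}
\|\nabla z\|_p\lesssim\|\nabla z\|_2+\sup\Big\{(z,v)+\int\Bb\nabla z:\nabla v~:~v\in V\cap C_c^\infty,~\|\nabla v\|_{p'}\le1\Big\}.
\end{equation}

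\begin{prop}[Large-scale $L^p$ estimate]\label{prop:CZ}
Assume~\eqref{eq:close}. Let $z\in V$ and $0\le\varphi\in L^2\cap L^p$ satisfy $|\mathfrak a(z,v)|\le\int\varphi\,M\nabla v$ for all $v\in V$. Then
\[\|M\nabla z\|_{L^2\cap L^p}\lesssim\|\varphi\|_{L^2\cap L^p}.\]
\end{prop}

\begin{proof}
Since $b_n\ge0$, testing with $z$ gives the $L^2$ bound. Let $0<\vartheta<\frac1{10}$ and $L\ge L_0/\vartheta$, to be chosen below; until then, constants do not depend on them. Set
\[\varrho:=L\ell,\qquad r:=\vartheta\varrho,\qquad Y:=\|M_\varrho\nabla z\|_p.\]
Note that $Y$ is finite because $\nabla z\in L^2$. We split the proof into three steps.

\step1 Low frequencies: proof that
\begin{equation}\label{eq:low}
\|\nabla S_rz\|_p\lesssim\|\varphi\|_{L^2\cap L^p}+\vartheta^{-\frac32}\Big(\Lambda^{-\frac12}+r+\frac1{\vartheta L}\Big)Y.
\end{equation}
Let $v\in V\cap C_c^\infty$ with $\|\nabla v\|_{p'}\le1$, and set $g(x):=\fint_{B_{3r}(x)}|\nabla v|$ and $W:=SS_rv$. Then
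\[M\nabla S_rv+(\nabla W)^*+r(\nabla^2W)^*\lesssim g.\]
In particular $|\mathfrak a(z,S_rv)|\lesssim\|\varphi\|_p$. Moreover, by Fubini's theorem and Jensen's inequality,
\[\int g\,(|\nabla z|+M\nabla z)\lesssim\|M_{4r}\nabla z\|_p\lesssim\vartheta^{-3/2}Y.\]
We apply~\eqref{eq:cons1} to this $W$, with $z$ as the test field. By symmetry,
\[\Big|\sum_nb_n(Sz,SS_rv)-\int\Bb\nabla z:\nabla W\Big|\lesssim\Big(\Lambda^{-\frac12}+\frac\ell r\Big)\vartheta^{-\frac32}Y.\]
We have $|\nabla W-\nabla S_rv|\lesssim\frac\ell rg$. As $\Bb$ is Lipschitz, we also have $|\Bb S_r\nabla v-S_r(\Bb\nabla v)|\lesssim rg$. So $\int\Bb\nabla z:\nabla W$ can be replaced by $\int\Bb\nabla S_rz:\nabla v$ with an error $O((\frac\ell r+r)\vartheta^{-3/2}Y)$. Since $(z,S_rv)=(S_rz,v)$, the claim follows from~\eqref{eq:classical} applied to $S_rz$.

\step2 High frequencies: proof that
\begin{equation}\label{eq:high}
Y\lesssim(\vartheta+L^{-1})Y+\|\nabla S_rz\|_p+\|\varphi\|_p.
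\end{equation}
Write $\sum_nb_n(Sz,Sv)=\int\mathfrak b_x(z,v)\,dx$, with $\mathfrak b_x(z,v):=\sum_n\theta_\ell(X_n-x)b_n(Sz,Sv)$. The form $\mathfrak b_x$ is defined on $H^1_{\rm loc}$, is nonnegative, and vanishes on constants. By Lemma~\ref{lem:trace}(iii),
\[|\mathfrak b_x(z,v)|\lesssim M\nabla z(x)\,M\nabla v(x).\]
Fix $x_0$; all balls below are centered at $x_0$. Set
\[c:=\fint_{B_{4\varrho}}z,\qquad G:=M_{5\varrho}\nabla z(x_0),\qquad H:=\varrho^{-1}M_{4\varrho}(z-c)(x_0)\lesssim G.\]
Take $\psi\in C_c^\infty(B_{2\varrho};[0,1])$ equal to $1$ on $B_\varrho$, with $|\nabla\psi|\lesssim1/\varrho$. Bogovskii's operator gives $\mathcal B\in H_0^1(B_{2\varrho})^3$ with $\Div\mathcal B=\nabla\psi\cdot(z-c)$ and $\|\nabla\mathcal B\|_2\lesssim\varrho^{3/2}H$. We test with $v:=\psi(z-c)-\mathcal B\in V$. First,
\[(z,v)\ge\int_{B_\varrho}|\nabla z|^2-C\varrho^3GH.\]
Next, for each $x$, write $v=\psi(x)(z-c)+v_x$. By positivity $\mathfrak b_x(z,v)\ge\mathfrak b_x(z,v_x)$, and
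\[M\nabla v_x(x)\lesssim L^{-1}M\nabla z(x)+\varrho^{-1}M(z-c)(x)+M\nabla\mathcal B(x).\]
Only $x\in B_{3\varrho}$ contributes, so $\int\mathfrak b_x(z,v)\,dx\ge-C\varrho^3G(H+G/L)$. Finally, $\int\varphi M\nabla v\lesssim\varrho^3G\,M_{3\varrho}\varphi(x_0)$. Altogether,
\[M_\varrho\nabla z(x_0)^2\lesssim G\big(H+G/L+M_{3\varrho}\varphi(x_0)\big).\]
Splitting $z=(z-S_rz)+S_rz$ and using Poincar\'e's inequality, we find $H\lesssim\vartheta G+M_{4\varrho}\nabla S_rz(x_0)$. We take the $L^{p/2}$ norm in $x_0$ and use H\"older's inequality together with $\|M_{5\varrho}\nabla z\|_p\lesssim Y$. This gives~\eqref{eq:high}.

\step3 Conclusion.\\
Insert~\eqref{eq:low} into~\eqref{eq:high}. Choose $\vartheta$ small, then $L$ large, and then $\Lambda$ large, so that $r=\vartheta L\ell$ is small too. All the terms in $Y$ on the right can be absorbed. It remains to note that $M\nabla z\lesssim L^{3/2}M_\varrho\nabla z$.
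\end{proof}

We can now compare the microscopic and macroscopic velocities at a given time.

\begin{prop}[Error on the fluid velocity]\label{prop:static}
Assume~\eqref{eq:close}, and set
\[z:=Su_N-u,\qquad\Zc:=\|M\nabla z\|_{L^2\cap L^p}.\]
Then $\Zc\lesssim\|\Ec\|_p$ and $A+\|S^2u_N\|_{W^{1,\infty}}\lesssim1$.
\end{prop}

\begin{proof}
We have $S^2u_N=Su+Sz$. Subtract the weak form of the Stokes equation in~\eqref{eq:Doi} from~\eqref{eq:line}, and apply~\eqref{eq:cons1} with $W=Su$, as well as~\eqref{eq:cons2}. As $u\in C_b^2$, $|\nabla Su-\nabla u|\lesssim\ell$, and $\ell\le\Ec$ on $D$, we get
\[|\mathfrak a(z,v)|\lesssim\int\Big(\Ec+(\|\Ec\|_p+\eta A)\langle x\rangle^{-2}\Big)M\nabla v.\]
Proposition~\ref{prop:CZ} yields $\Zc\lesssim\|\Ec\|_p+\eta A\lesssim\Lambda^{-1/2}A$. Hence
\[\|\nabla Sz\|_\infty\lesssim\tau^{-\frac32}\|M\nabla z\|_\infty\lesssim\tau^{-\frac32}\ell^{-\frac3p}\Zc\lesssim\Lambda^{-\frac18+\kappa}A.\]
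On the other hand,~\eqref{eq:ambient} gives $A\lesssim1+\eta A+\|\nabla Sz\|_\infty$. Since $A$ is finite, $A\lesssim1$. Then $\eta A\lesssim\|\Ec\|_p$, and $Sz$ is bounded in $L^6$ with bounded gradient, which gives the remaining claims.
\end{proof}

\section{Conclusion: proof of the main results}\label{sec:concl}

\subsection{Proof of Proposition~\ref{prop:wp}}
In the manner of Ebin and Marsden~\cite{EM}, we write~\eqref{eq:Doi} as an ordinary differential equation for $\Phi$. Let $\Phi$ range over the open subset of $\operatorname{id}+\Xs$ consisting of diffeomorphisms with $\inf\det\nabla\Phi>0$. Define $\nu$ by~\eqref{eq:char}, and let $(u,P)$ solve the Stokes equation in~\eqref{eq:Doi}. The coefficient $\Bb$ is nonnegative and belongs to $H^3$. By the Lax--Milgram theorem and elliptic regularity, the map
\[(u,P)\mapsto\big(-\Div((\Id+\Bb)\nabla u)+\nabla P,\,\Div u\big)\]
is an isomorphism from $\Xs\times H^3$ onto $\Div(H^3)\times H^3$.

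The same holds for the operator pulled back by $\Phi$, which acts on $(u\circ\Phi,P\circ\Phi)$. Its coefficients and right-hand side are built from smooth functions of $\nabla\Phi$, from $h\circ\Phi$, and from integrals $\int\Theta(\nabla\Phi(y),r)\,\nu^\circ(y,dr)$ with $\Theta$ smooth. Expanding $\Theta$ in spherical harmonics in $r$ and using that $H^3$ is an algebra, we see that these are locally Lipschitz functions of $(\Phi,\nu^\circ)$. So is $u\circ\Phi\in\Xs$.

The Cauchy--Lipschitz theorem with parameters, applied to $\partial_t\Phi=u\circ\Phi$, gives existence, uniqueness, continuous dependence, and the lower semicontinuity of $T_*$. For $\nu^\circ=0$ we have $u=\Gc*h$ and $T_*=\infty$, which gives the last claim.\qed

\subsection{Proof of Theorem~\ref{th:main}}
As long as the particle dynamics exists, set $z:=Su_N-u$, and let $\Psi_t$ be the flow of the divergence-free field $u+S_\ell z$. The left-hand side of~\eqref{eq:close} is continuous in time and vanishes at $t=0$. Let $T_N\le T$ be the supremum of the times up to which the dynamics exists and~\eqref{eq:close} holds. We split the proof into four steps. In the first three, $t<T_N$, so that Sections~\ref{sec:line}--\ref{sec:CZ} apply with $A\lesssim1$.

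\step1 Deviation of the coarse-grained flow.\\
As $p>3$, Sobolev's inequalities give $\|S_\ell z\|_\infty\lesssim\Zc$. We also have $|\nabla S_\ell z|\lesssim M\nabla z(\Psi(y))$ on $\Psi(B_\ell(y))$. We compare the equations for $\Psi,\nabla\Psi$ with those for $\Phi,\nabla\Phi$. Since $u\in C_b^2$, Gronwall's inequality gives, for all $y$,
\begin{equation}\label{eq:dPsi}
\|\Psi_t-\Phi_t\|_\infty\lesssim\int_0^t\Zc,\qquad\sup_{B_\ell(y)}|\nabla\Psi_t-\nabla\Phi_t|\lesssim\int_0^t\big(\Zc+M\nabla z(\Psi(y))\big).
\end{equation}

\step2 Deviation of the rods.\\
Let $n\in\Nc_j$, and set $\zeta_n:=\ell^{-1}\|Sz\circ\gamma_n-S_\ell z(\Psi(X_n^\circ))\|_{L^2(-1,1)}$. We have $u_N(\gamma_n(s))=\partial_tX_n+\ell s\,\partial_tR_n$. Insert $S^2u_N=Su+Sz$ into~\eqref{eq:vel} and expand $u$ at $X_n$. This gives
\begin{align*}
\partial_tX_n&=u(X_n)+S_\ell z(\Psi(X_n^\circ))+\tfrac{\beta\ell}{4\pi}R_n+O(\ell(\zeta_n+\eta)),\\
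\partial_tR_n&=(\Id-R_n\otimes R_n)\nabla u(X_n)R_n+O(\zeta_n+\eta).
\end{align*}
The reference quantities, all evaluated at $X_n^\circ$, satisfy
\begin{align*}
\partial_t(\Psi+\ell o_j)&=u(\Psi)+S_\ell z(\Psi)+\ell\nabla u(\Phi)o_j+\tfrac{\beta\ell}{4\pi}\hat r_j,\\
\partial_t\hat r_j&=(\Id-\hat r_j\otimes\hat r_j)\nabla u(\Phi)\hat r_j.
\end{align*}
The terms $S_\ell z(\Psi)$ cancel in the difference. Moreover
\begin{gather*}
|u(X_n)-u(\Psi)-\ell\nabla u(\Phi)o_j|\lesssim\ell(\xi_n+\ell+\|\Psi-\Phi\|_\infty),\\
|\nabla u(X_n)-\nabla u(\Phi)|\lesssim\ell+\|\Psi-\Phi\|_\infty.
\end{gather*}
By Gronwall's inequality and~\eqref{eq:dPsi},
\begin{equation}\label{eq:xi}
\xi_n(t)\lesssim\eta+\int_0^t(\Zc+\zeta_n).
\end{equation}
Lemma~\ref{lem:trace}(iii) controls $\zeta_n$ in two ways:
\begin{equation}\label{eq:zeta}
\Big(\frac1\Lambda\sum_{n:|X_n^\circ-y|\le\ell}\zeta_n^2\Big)^{\frac12}\lesssim M\nabla z(\Psi(y)),\qquad\max_n\zeta_n\lesssim(\log\Lambda)\|M\nabla z\|_\infty.
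\end{equation}

\step3 Closing the estimates.\\
We combine~\eqref{eq:dPsi}, \eqref{eq:xi}, and the first bound in~\eqref{eq:zeta}, and take the norm of $L^p(B^\circ)$ in $y$. Since $\Psi$ preserves volume, Proposition~\ref{prop:static} yields
\[\|\Ec(t)\|_p\lesssim\eta\log\Lambda+\int_0^t\Zc\lesssim\eta\log\Lambda+\int_0^t\|\Ec\|_p.\]
No logarithm multiplies the integral, so Gronwall's inequality gives
\begin{equation}\label{eq:Zfinal}
\Zc\lesssim\eta\log\Lambda,\qquad\|M\nabla z\|_\infty\lesssim\ell^{-\frac3p}\Zc\lesssim\Lambda^{\frac\kappa4}\eta\log\Lambda.
\end{equation}
We return to~\eqref{eq:dPsi} and~\eqref{eq:xi}, now with the second bound in~\eqref{eq:zeta}, and obtain
\begin{equation}\label{eq:improved}
\|\Psi-\Phi\|_{W^{1,\infty}}+\max_n\xi_n\lesssim\Lambda^{\frac\kappa4}\eta(\log\Lambda)^2\lesssim\Lambda^{-\frac12-\frac\kappa2}.
\end{equation}
By Lemma~\ref{lem:sep} the dynamics extends beyond $T_N$. For large $\Lambda$,~\eqref{eq:improved} strictly improves on~\eqref{eq:close}. Hence $T_N=T$.

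\step4 Conclusion.\\
The bounds on the separation and on the trajectories follow from Lemma~\ref{lem:sep} and~\eqref{eq:improved}. If $\varphi$ is bounded and Lipschitz with norm at most $1$, the bound on the trajectories gives
\[\int\varphi\,d\nu_N=\sum_j\int\varphi(\Phi(y),\hat r_j(y))\,\frac1\Lambda\sum_{n\in\Nc_j}\theta(y_n)\,dy+O(\Lambda^{-\frac12-\frac\kappa2}).\]
By~(H2) with $k=0$, the main term is $\int\varphi\,d\nu+O(\eta)$.

It remains to estimate $u_N-u=z+(u_N-Su_N)$. By~\eqref{eq:Zfinal}, $\|z\|_6\lesssim\eta\log\Lambda$. Test~\eqref{eq:micro} with $u_N$, and split $u_N=S^2u_N+(u_N-S^2u_N)$ in the integral. The quantities $\|h_N\|_{L^1\cap L^2}$ and $\sum_n|\Fc_n|$ are $O(1/\ell)$, while $S^2u_N$ and $u_N(X_n)$ are bounded. This gives $\|\nabla u_N\|_2^2\lesssim\ell^{-1}+\tau\|\nabla u_N\|_2$. Therefore
\[\|u_N-Su_N\|_2\lesssim\tau\ell\|\nabla u_N\|_2\lesssim\tau\ell^{1/2}\le\eta,\]
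and the proof is complete.\qed

\subsection{Proof of Theorem~\ref{th:data}}\label{sec:data}
We place the rods on interwoven lattices of lines, as in crystallographic rod packings~\cite{OA}, and adjust the densities by a random thinning with small variance. We split the proof into three steps.

\step1 Lattices of sites, and proof of~(H1).\\
Let $q_j\in\Z^3$ be a primitive vector parallel to $r_j$, and let $Q_j\in GL_3(\Z)$ have third column $q_j$. Choose $z_1,\ldots,z_J\in\R^3$ such that $(z_i-z_j)\cdot(q_i\times q_j)\notin\Z$ for $i\ne j$. For an integer $P$, consider
\[\mathbb L:=\{n\in\Z^3:Pn_1+P^2n_2+n_3\in P^3\Z\}.\]
This lattice has index $P^3$ and basis $(1,0,-P)$, $(P,-1,0)$, $(0,P,0)$. It meets the third coordinate axis exactly at the multiples of $P^3$. Set $\lambda_0:=3K/P^3$, and choose $P\simeq\Lambda^{1/6}$ such that $\Lambda(\lambda_0P)^3\max_j\|\rho_j\|_\infty\le1$. Then $\lambda_0\simeq\Lambda^{-1/2}$. The sites of the $j$th family are the points of
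\[\ell\lambda_0(z_j+Q_j\mathbb L).\]
In units of $\ell$, this lattice has a basis of length $O(\Lambda^{-1/3})$ and cells of volume $(\lambda_0P)^3$.

Draw through each site the line with direction $r_j$. Two distinct lines of the same family are at distance at least $\ell\lambda_0/|q_j|$. Two lines of families $i\ne j$ are at distance at least
\[\ell\lambda_0\,\dist\big((z_i-z_j)\cdot(q_i\times q_j),\Z\big)\big/|q_i\times q_j|\gtrsim\ell\lambda_0.\]
Two sites on the same line are at least $3K\ell$ apart. So any bounded set of sites satisfies~(H1).

\step2 Thinning, and proof of~(H2).\\
Set $\pi_j(x):=\Lambda(\lambda_0P)^3\rho_j(x)\in[0,1]$ and $m:=\lfloor\Lambda^{1/48}\rfloor$. Group the sites of each family into blocks of $m\times m\times m$ sites along the above basis. In each block we use systematic sampling~\cite{Madow}, independently of the other blocks. That is, we lay consecutive half-open intervals of lengths $\pi_j(x)$ on the real line, one for each site $x$, and we keep the sites whose interval meets $U+\Z$, where $U$ is uniform in $[0,1)$. Each site is kept with probability $\pi_j(x)$, and the number of sites kept in a block differs from its mean by at most $1$. We put a rod with direction $r_j$ at each kept site.

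Fix $j$, $y$, and $|k|\le\Lambda^{1/4+\kappa}$. In the expectation of $\Delta_j(y,k)$, replacing $\rho_j(x)$ by $\rho_j(y)$ costs $O(\ell)$. What remains is the error in a Riemann sum for the function $\theta(y')\exp(ik\cdot y')$. Distinct points of the dual lattice are at distance $\gtrsim\Lambda^{1/3}\gg|k|$, so by Poisson's formula this error is smaller than any power of $1/\Lambda$. Thus $|\mathbb E\Delta_j(y,k)|\lesssim\eta$.

On a block, the same function oscillates by $O(m\Lambda^{-1/12+\kappa})$. The centered contribution of a block to $\Lambda\Delta_j(y,k)$ is therefore $O(1+m^4\Lambda^{-1/12+\kappa})=O(\Lambda^\kappa)$. Only $O(\Lambda/m^3)=O(\Lambda^{15/16})$ blocks contribute. Hoeffding's inequality~\cite{Hoeffding} gives
\[\mathbb P\big(|\Delta_j-\mathbb E\Delta_j|\ge\eta\big)\le4\exp\big(-c\Lambda^{\frac1{16}-4\kappa}\big),\]
and $\frac1{16}-4\kappa>\frac1{50}$. The function $\Delta_j$ vanishes for $y$ outside a fixed ball. By~\eqref{eq:regime}, its Lipschitz constant in $(y,k)$ is at most a power of $\Lambda$. A union bound over a net of polynomial size proves~(i).

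\step3 Proof of~(ii).\\
Partition $\Sp^2$ into sets $O_1,\ldots,O_J$ with nonempty interior and diameter at most $1/i$. Choose pairwise non-parallel rational directions $r_j\in O_j$, and set $\rho_j(y):=\int_{O_j}\nu^\circ(y,r)\,dr$. The corresponding datum $\nu_i^\circ$ of the form~\eqref{eq:species} satisfies $\|\nu_i^\circ-\nu^\circ\|_*\lesssim1/i$. By Proposition~\ref{prop:wp}, for large $i$ the associated solution exists on $[0,T]$, and its flow converges to $\Phi$ in $C^1([0,T];\operatorname{id}+\Xs)$ as $i\uparrow\infty$. Hence $u_i\to u$ uniformly and $d_{\rm BL}(\nu_i^t,\nu^t)\to0$ uniformly on $[0,T]$.

For each such $i$, part~(i) and Theorem~\ref{th:main} provide, for all large $\Lambda$, a configuration without collision on $[0,T]$ for which the errors with respect to $(u_i,\nu_i)$ are at most $1/i$. It suffices to let $i$ tend to infinity slowly enough with $\Lambda$.\qed

\end{document}
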